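\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Limits of special subvarieties in the space of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cP$ be the space of polynomials of degree $d\ge 3$ with marked critical points, and let $1\le q\le d-2$. We classify the closed positive currents of bidimension $(q,q)$ supported on the locus where $d-1-q$ given critical orbits are bounded: they are the sums of bifurcation currents of special subvarieties. In particular, the products of the bifurcation currents of at most $d-2$ distinct critical points are extremal. We also determine when a sequence of special curves converges to a bifurcation current of its Zariski closure, which answers a question of Favre and Gauthier, and we prove an analogue of the equidistribution theorem of Clozel and Ullmo. These results hold for individual irreducible components over $\C$, with no average over Galois conjugates.
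\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

In \cite[\S 8.8]{FG22}, Favre and Gauthier ask how special curves are distributed in the space of polynomials of degree $d$. Given a sequence of curves defined by critical orbit relations, is every limit of the normalized currents of integration a bifurcation current $T_I\wedge[Z]$ of some special subvariety $Z$? The question is a dynamical counterpart of the theorem of Clozel and Ullmo \cite{CU} on sequences of special subvarieties of a Shimura variety.

Earlier results concern the two extreme dimensions. Dujardin and Favre \cite{DF} proved that the full hypersurfaces $f^n(c)=f^m(c)$ equidistribute, and Favre and Gauthier \cite{FG15} treated Galois invariant finite sets of postcritically finite (PCF) polynomials. In a related setting, Ji and Xie \cite{JXg} use arithmetic equidistribution to study small curves in a family of dynamical systems. The Zariski closure of a sequence of special subvarieties is described by the dynamical Andr\'e--Oort conjecture of Baker and DeMarco \cite{BD}, recently proved by Ji and Xie \cite{JX}. Here we study the distribution inside that closure.

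We first fix some terminology. Let $d\ge3$ and let $\cP\simeq\C^{d-1}$ be the space of $x=(c_0,\dots,c_{d-2},b)$ with $\sum c_i=0$. To $x$ we attach the monic centered polynomial
$$f_x(z)=b+d\int_0^z\prod_i(t-c_i)\,dt$$
and its Green function $g_x=\lim d^{-m}\log^+|f_x^m|$. Put
$$G_i(x)=g_x(c_i),\qquad G=\max_iG_i,\qquad T_i=dd^cG_i,\qquad T_I=\bigwedge_{i\in I}T_i.$$
The \emph{degree} of a closed positive current $S$ of bidimension $(q,q)$ is $\deg S=\int S\wedge(dd^cG)^q$.

Let $Z\subset\cP$ be an irreducible subvariety of dimension $n\ge1$. A critical point is \emph{passive} on $Z$ if it is persistently preperiodic, and \emph{active} otherwise. The active critical points fall into classes of dynamically related points, and $Z$ is \emph{special} if there are exactly $n$ classes (see Section~\ref{special}). In each class we choose a \emph{representative} whose Green function is largest. A sequence of irreducible subvarieties of $Z$ is \emph{generic} in $Z$ if every proper subvariety of $Z$ contains only finitely many of its terms. Any sequence of irreducible subvarieties of $\cP$ has a subsequence which is generic in some $Z$.

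On a special curve each $G_i$ is a constant multiple of $G$. These ratios decide the answer to the question above.

\begin{thm}
\label{curves}
Let $(C_k)$ be a sequence of distinct special curves which is generic in a subvariety $Z$ of dimension $n$. Then $Z$ is special. Pass to a subsequence along which each ratio $(G_i/G)|_{C_k}$ converges, and let $I$ be the set of representatives on $Z$ for which the limit is $0$.
\begin{enumerate}
\item If $|I|=n-1$, then $[C_k]/\deg C_k$ converges to $T_I\wedge[Z]/\deg(T_I\wedge[Z])$.
\item Otherwise, no limit of $[C_k]/\deg C_k$ is a multiple of a current $T_{I'}\wedge[Z]$.
\end{enumerate}
\end{thm}

The second case occurs already for cubic polynomials, where the limit need not be a bifurcation current of any special subvariety (Remark~\ref{example}). So the answer is negative without a condition on the ratios.

The first case comes from a rigidity property of bifurcation currents, valid in every dimension. Fix $1\le q\le d-2$ and let
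$$K_q=\{x\in\cP: G_q(x)=\dots=G_{d-2}(x)=0\}.$$
Call a special subvariety $Z$ of dimension $n\ge q$ \emph{adapted} if the active points among $c_q,\dots,c_{d-2}$ lie in exactly $n-q$ classes. If $I$ is the set of representatives of these classes, let $R_Z$ be the multiple of $T_I\wedge[Z]$ of degree one. It is supported in $K_q$.

\begin{thm}
\label{classification}
Every closed positive current of bidimension $(q,q)$ on $\cP$ supported in $K_q$ is a countable sum $\sum_Zt_ZR_Z$ over adapted special subvarieties, with $t_Z\ge0$ and $\sum t_Z<\infty$.
\end{thm}

\begin{cor}
\label{extremal}
Up to a scalar, $T_q\wedge\dots\wedge T_{d-2}$ is the only closed positive current of bidimension $(q,q)$ supported in $K_q$ which gives no mass to algebraic hypersurfaces. In particular, it is extremal among closed positive currents.
\end{cor}

This is a parameter space version of the rigidity of the Green currents of H\'enon type maps; see \cite{DS}. Our last application is the analogue of \cite{CU}. For $Y\subset\cP$ irreducible, let $\mu_Y=(dd^cG)^{\dim Y}\wedge[Y]/\deg Y$ be its bifurcation measure.

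\begin{thm}
\label{CU}
For each $k$, let $Y_k$ be any irreducible component over $\C$ of a locus
$$\{x\in\cP: f_x^{n_i}(c_i)=f_x^{m_i}(c_i)\text{ for }q\le i\le d-2\},$$
where the integers $n_i>m_i\ge0$ depend arbitrarily on $k$. After passing to a subsequence, there is an adapted special subvariety $Z$ containing all $Y_k$ such that $[Y_k]/\deg Y_k\to R_Z$ and $\mu_{Y_k}\to\mu_Z$.
\end{thm}

Let us outline the argument. An irreducible component need not be Galois invariant, so equidistribution over number fields does not apply to it. We begin instead at infinity. There the locus where the given critical orbits are bounded is covered by nested open sets, which we call tubes. The mass of our current in each tube is forced by Siu's inequality and a product formula. This is Yuan's method for the equidistribution of small points \cite{Yuan}, in the function field form of \cite{Faber,Gubler}, adapted to currents. Next, using the puzzles and wringing deformations of Branner and Hubbard \cite{BH1,BH2}, we show that almost every nest of tubes shrinks to one leaf. This identifies the slices of the current near infinity. Finally we carry the equality to all slices, including those which meet the connectedness locus. That step uses plurisubharmonic envelopes and the orthogonality relation, as in the work of Berman and Boucksom \cite{BB}.

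Section~\ref{statements} states the general theorem behind these results, and Section~\ref{notation} collects the tools that we quote. The masses of the tubes are computed in Section~\ref{tubes}. Sections~\ref{dynamics} and~\ref{shrinking} show that tubes shrink, and Section~\ref{propagation} contains the propagation step. We finish the proofs in Section~\ref{conclusion}.

\section{Statement of the main result}
\label{statements}

\begin{thm}
\label{main}
Let $Z\subset\cP$ be irreducible of dimension $n$, let $1\le q<n$, and put $J=\{0,\dots,q-1\}$ and $I=\{q,\dots,n-1\}$. Assume that for each $c_l$ which is active on $Z$ there are $j(l)\in I\cup J$ and $\lambda_l\in(0,1]$ with
\begin{equation}
\label{star}
G_l=\lambda_lG_{j(l)}\quad\text{on }Z.
\end{equation}
Let $S_k$ be closed positive currents of bidimension $(q,q)$ and degree one on $\cP$ such that
\begin{enumerate}
\item $\supp S_k\subset Z\cap\{G_i\le\e_kG\text{ for all }i\in I\}$, where $\e_k\to0$;
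\item each proper subvariety of $Z$ has zero mass for $S_k$ when $k$ is large.
\end{enumerate}
Then $S_k$ converges to $R:=T_I\wedge[Z]/\deg(T_I\wedge[Z])$.
\end{thm}

\begin{remarks}
(1) Every special subvariety satisfies \eqref{star} once its representatives are numbered $0,\dots,n-1$, in any order.

(2) The sequence may be constant, in which case the theorem is a uniqueness statement. The $S_k$ may also be normalized reducible cycles whose components are generic in $Z$.

(3) Theorem~\ref{main} and Corollary~\ref{extremal} do not depend on the preprint \cite{JX}. We use it in the three theorems of the introduction only to know that the varieties $Z$ which appear there are special.
\end{remarks}

\section{Notation and preliminaries}
\label{notation}

\subsection{Green functions}
Write $a_{i,m}(x)=f_x^m(c_i)$ and $\|x\|=\max\{1,|c_i|,|b|^{1/d}\}$. Let $K_x$ be the filled Julia set, $\mu_x$ its equilibrium measure, and
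$$\Phi_x:\{g_x>G(x)\}\longrightarrow\{|z|>e^{G(x)}\}$$
the B\"ottcher isomorphism, so that $\Phi_x(z)=z+O(1/z)$. We use the following standard uniform estimates \cite{BH1,DF}:
\begin{equation}
\label{est1}
G=\log\|x\|+O(1),\qquad \max\{g_x(z),G\}=\max\{\log^+|z|,G\}+O(1),
\end{equation}
and, for $|z|\ge C\|x\|$,
\begin{equation}
\label{est2}
f_x(z)/z^d=1+O(\|x\|/|z|),\qquad \Phi_x(z)/z=1+O(\|x\|/|z|).
\end{equation}

\subsection{Currents}
We normalize $dd^c$ by $dd^c\log|z|=\delta_0$, and refer to \cite{BT} and \cite[Chapter III]{Dem} for products of closed positive currents with locally bounded plurisubharmonic (psh) functions. Products with $[Z]$ can be computed on a resolution, and give no mass to proper subvarieties of $Z$. If two continuous psh exhaustions differ by a bounded function on $\supp S$, their Monge--Amp\`ere measures against $S$ have the same total mass. The same comparison shows that currents of bounded degree have locally bounded mass.

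Suppose that $\varphi_1,\dots,\varphi_s$ are locally uniform limits of functions $t^{-1}\log^+|y_{i,t}|$, with $y_{i,t}$ holomorphic. Pulling back the corresponding identities on $\C^s$ and passing to the limit gives
\begin{equation}
\label{max}
(dd^c\max_i\varphi_i)^s=\bigwedge_idd^c\varphi_i,\qquad (dd^c\max_i\varphi_i)^{s+1}=0.
\end{equation}
The first current is supported where all $\varphi_i$ vanish. Under \eqref{star} we have $G=\max_{i\in I\cup J}G_i$ on $Z$, so
\begin{equation}
\label{top}
T_I\wedge[Z]\wedge(dd^cG)^q=T_I\wedge T_J\wedge[Z]=(dd^cG)^n\wedge[Z]\ne0.
\end{equation}
Thus $R$ is well defined. Also, the $G_i$ with $i\in I\cup J$ are nonzero and pairwise nonproportional on $Z$.

\subsection{Special subvarieties}
\label{special}
Let $Z\subset\cP$ be irreducible of dimension $n\ge1$. Two active critical points $c_i,c_j$ are \emph{related} if the orbit of $(c_i,c_j)$ under $f\times f$ is not Zariski dense, over the function field of $Z$. The generic polynomial of $Z$ is not conjugate to a power map or to $\pm$ a Chebyshev polynomial. By \cite[Theorem 6.24]{MS}, a relation therefore means that a polynomial commuting with an iterate of $f$ sends an iterate of one point to an iterate of the other. Hence related points have proportional Green functions.

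By \eqref{est1}, the critical values of the representatives define a proper map on $Z$. So there are always at least $n$ classes. We quote the following theorem. Its dimension hypothesis in \cite{JX} is automatic here, because $\cP$ maps to moduli space with finite fibers.

\begin{thm}[{\cite[Theorems 1.3 and 1.5]{JX}}]
\label{JX}
If $c_i$, $i\in I'$, are active and pairwise unrelated on $Z$, and $|I'|\le n$, then $T_{I'}\wedge[Z]\ne0$. Moreover, $Z$ is special if and only if its PCF parameters are Zariski dense.
\end{thm}

\subsection{Auxiliary polynomials}
Let $\tilde Z\to Z$ be a resolution, and let $X$ be a smooth projective compactification of $\tilde Z$ whose boundary is a divisor. Given regular functions $y_1,\dots,y_s$ on $Z$, we blow up the boundary until $[1:y_1:\dots:y_s]$ is a morphism, and write $D(y_1,\dots,y_s)$ for the pullback of the hyperplane at infinity. This divisor is nef.

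For a $\Q$-divisor $A$ supported on the boundary, $\gamma_A$ denotes a continuous Green function of $A$ on $\tilde Z$. It is well defined up to a bounded function, and $\gamma_{D(y)}=\log\max\{1,|y_i|\}$.

\begin{lemma}
\label{Siu}
Let $A,F$ be nef $\Q$-divisors supported on the boundary, and let $t>0$ be rational with $A^n>nt\,A^{n-1}\cdot F$. For arbitrarily large $h$ there is a polynomial $Q$, not identically zero on $Z$, such that
$$\log|Q|\le h(\gamma_A-t\gamma_F)+C_Z\log\|x\|+O_Q(1),$$
where $C_Z$ depends only on $Z$.
\end{lemma}

\begin{proof}
By Siu's inequality \cite[Theorem 2.2.15]{Laz}, $A-tF$ is big. A nonzero section of $h(A-tF)$ is a regular function on $\tilde Z$, hence on the normalization of $Z$. Multiply it by a fixed nonzero element of the conductor.
\end{proof}

\section{Tubes at infinity and their masses}
\label{tubes}

Through Section~\ref{propagation} we keep the hypotheses of Theorem~\ref{main}. We call an active $c_l$ \emph{free} if $j(l)\in J$ and \emph{bound} if $j(l)\in I$. Put $Z_0=Z\cap\{G_i=0,\ i\in I\}$.

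Choose integers $1=e_0<e_1<\dots<e_{q-1}$ such that
\begin{equation}
\label{heights}
\lambda_le_{j(l)}\notin d^{\ZZ}\lambda_{l'}e_{j(l')}\quad\text{whenever $c_l,c_{l'}$ are free and }j(l)\ne j(l').
\end{equation}
Each $e_j$ only has to avoid a set of density zero. Choose $N$ with $d^N\ge4de_{q-1}$. Let $\ell_0,\dots,\ell_{q-1}$ be arbitrary linear forms on $\cP$, and set
$$w_j=a_{j,N}+\ell_j\quad(j\in J),\qquad w=w_0,\qquad u_j=w_j-w^{e_j}\quad(1\le j<q).$$
Let $\pi=(w,u):Z\to\C^q$. When $q=1$ there are no $u_j$. For a large $\rho_0$ and for $m\ge m_0:=N+2$, define
\begin{align*}
\BB&=\{(w,u):|w|>\rho_0,\ |u_j|<|w|\},\\
\Omega_m&=\{x\in\pi^{-1}(\BB):|a_{i,m}(x)|<|w(x)|\text{ for }i\in I\}.
\end{align*}
Below, $o(1)$ refers to $\rho_0\to\infty$ and is uniform in $m$. We enlarge $\rho_0$ finitely many times, independently of $m$.

\begin{lemma}
\label{omega}
\begin{enumerate}
\item If $x\in Z$ and $G=\max_{j\in J}G_j$ at $x$, then $\max\{1,|w|,|u_j|\}\ge c\|x\|^{4d}$ for a constant $c>0$. For all $m\ge1$ the map $(\pi,(a_{i,m})_{i\in I}):Z\to\C^n$ is finite.
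\item On $\Omega_m$ we have $G_i\le2d^{N-m}G$ for $i\in I$, as well as $G=G_{q-1}$ and $\Phi_x(a_{j,N})=w^{e_j}(1+o(1))$ for $j\in J$.
\item $\Omega_{m+1}\subset\Omega_m$, and $\Omega_m$ contains $\pi^{-1}(\BB)\cap\{G_i\le d^{-m}G,\ i\in I\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\ell_j=O(\|x\|^d)$. If $G=G_j$ is large and $j\in J$, then $|w_j|\asymp\|x\|^{d^N}$ by \eqref{est1}, which gives the inequality in (1). If $G=G_i$ is large and $i\in I$, then $|a_{i,m}|\asymp\|x\|^{d^m}$. So the map in (1) is proper.

Since $\log|w|\le d^NG+O(1)$, the function $G$ is large on $\pi^{-1}(\BB)$. On $\Omega_m$, \eqref{est1} gives $d^mG_i\le d^NG+O(1)\le2d^NG$. So (1) applies and $|w|\ge c\|x\|^{4d}$. It follows that $a_{j,N}=w^{e_j}(1+o(1))$, and \eqref{est2} gives (2).

When $|w|\ge c\|x\|^{4d}$, the set $\{|z|\ge|w|\}$ is forward invariant, so $\Omega_{m+1}\subset\Omega_m$. Finally, if $G_i\le d^{-m}G$ for all $i\in I$, then (1) applies and $|a_{i,m}|=O(\|x\|)<|w|$.
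\end{proof}

Let $S$ be a closed positive current of bidimension $(q,q)$ and degree one supported in $Z\cap\{G_i\le d^{-m}G,\ i\in I\}$. On its support $\pi$ is proper and $\log^+\max_j|w_j|=d^NG+O(1)$. Since $\pi$ and $(w_j)$ differ by an automorphism of $\C^q$, we get $\pi_*S=d^{Nq}[\C^q]$.

The set $\Omega_m$ is a finite branched cover of a connected open subset of $\C^n$, so it has finitely many components $U$. By Lemma~\ref{omega}(3), $\pi_*(S|_U)$ is a closed current of top dimension on $\BB$. We may therefore define $S(U)\ge0$ by
$$\pi_*(S|_U)=d^{Nq}S(U)\,[\BB],\qquad \sum_US(U)=1.$$

\begin{prop}
\label{masses}
For each $m\ge m_0$ and each component $U$ of $\Omega_m$, we have $S_k(U)\to R(U)$.
\end{prop}

We need a product formula. Let $\sigma_0$ be a smooth probability form with compact support in the unit polydisc of $\C^{q-1}$, and put $S^\flat=S\wedge u^*\sigma_0$. This is a closed positive current of bidimension $(1,1)$, and $w$ is proper on its support.

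\begin{lemma}
\label{product}
Let $Q$ be a polynomial whose zero set has no mass for $S$. Suppose that $|Q|\le C|w|^{r_U}$ on $U\cap\supp S^\flat$ for every component $U$ of $\Omega_m$. Then $\sum_Ur_US(U)\ge0$.
\end{lemma}

\begin{proof}
Divide $S^\flat$ by $d^{Nq}$, so that $w_*S^\flat=[\C]$. Put $\lambda=\frac12\log(1+|w|^2)$, take $r>\max|r_U|$, and let $\psi_t=\max\{\log|Q|+r\lambda,-t\}$.

Fix $\delta>0$ and replace $\psi_t$ on each $U$ by $\max\{\psi_t,(r_U+r+\delta)\lambda-C'\}$. For large $C'$ this defines a psh function near $\supp S^\flat$. It equals $\psi_t$ on any prescribed compact set. On $U\cap\supp S^\flat$ it equals $(r_U+r+\delta)\lambda-C'$ when $|w|$ is large. By Stokes' formula, its Laplacian has mass $\sum(r_U+r+\delta)S(U)$ against $S^\flat$. Letting $C'\to\infty$ and $\delta\to0$ gives
$$\int dd^c\psi_t\wedge S^\flat\le r+\sum_Ur_US(U).$$
On $\{\psi_t>-t\}$ we have $dd^c\psi_t=r\,dd^c\lambda$. These open sets increase to $\{Q\ne0\}$, which has full mass. So the lower limit of the left side as $t\to\infty$ is at least $r$.
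\end{proof}

\begin{proof}[Proof of Proposition~\ref{masses}]
Take $M$ much larger than $m$, and put $\e=d^{-m-1}$ and $\tau=d^{-M}$. Let $y$ be the list of the $n-1$ functions $u_j^{d^{M-m}}$ and $a_{i,M}$, $i\in I$. On a suitable $X$ consider the nef divisors
$$F=D(w),\qquad L_0=\tau D(y),\qquad L=\tau D(w,y),\qquad L'=\tau D(w^{\e/\tau},y).$$
We also arrange that the ratios $y_s/w^{\e/\tau}$ are morphisms to $\PP^1$.

The divisor $E=L'-L$ is effective and supported in $\{w=\infty\}$, and these ratios vanish on its support. So near $\supp E$ the function $|w|$ is large, $|u_j|\le|w|^{1/d}$, and $|a_{i,M}|\le|w|^{d^{M-m-1}}$. The two cases in the proof of Lemma~\ref{omega}(1) give $\|x\|\le|w|^{1/2}$ there, and then \eqref{est2} forces $|a_{i,m}|<|w|$. Thus each connected component of $\supp E$ has a connected neighborhood whose trace on $\tilde Z$ maps into a single component $U$ of $\Omega_m$. Accordingly we write $E=\sum_UE_U$, with disjoint supports.

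Each $L+E_U$ is nef. Indeed, a curve not contained in $\supp E_U$ meets $E_U$ nonnegatively. On a curve contained in $\supp E_U$, the degree of $L+E_U$ is that of $L'$.

The number $\Delta=L^{n-1}\cdot F$ is positive by Lemma~\ref{omega}(1). We have $L_0^n=0$, $F^2\equiv0$ and $L_0\le L\le L_0+\tau F$, whence $L^n\le n\tau\Delta$. Since $L'\ge\e F$, the nonnegative numbers $p_U=L^{n-1}\cdot E_U/(\e\Delta)$ satisfy
\begin{equation}
\label{sum}
\sum_Up_U\ge1-n\tau/\e.
\end{equation}

Fix $U$ and a rational $\eta\in(0,1)$. The divisor $A=L+\eta E_U=(1-\eta)L+\eta(L+E_U)$ is nef, and
$$A^n\ge n\eta(1-\eta)^{n-1}\e p_U\Delta,\qquad A^{n-1}\cdot F=\Delta.$$
So Lemma~\ref{Siu} applies to every rational $t$ with $0<t<\eta(1-\eta)^{n-1}\e p_U$.

For large $k$ we have $\e_k\le\tau$. On $\supp S_k^\flat\cap\{|w|>\rho_0\}$ we then have $\gamma_L=\tau\log|w|+O(1)$. Moreover, $\gamma_{E_U}\le\e\log|w|+O(1)$ on $U$, and $\gamma_{E_U}$ is bounded outside $U$. For each $Q$ given by Lemma~\ref{Siu}, hypothesis (2) of Theorem~\ref{main} lets us apply Lemma~\ref{product} when $k$ is large. We obtain $h(\tau+\eta\e S_k(U)-t)+C_Z\ge0$. Letting $k$ and then $h$ tend to infinity, and optimizing $t$, we find
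\begin{equation}
\label{lower}
\liminf_kS_k(U)\ge(1-\eta)^{n-1}p_U-\frac{\tau}{\eta\e}.
\end{equation}

The constant sequence $R$ satisfies the same hypotheses, so \eqref{lower} also holds for $R(U)$. Taking $\eta$ small and then $M$ large, \eqref{sum} shows that the right sides of \eqref{lower} add up to at least $1-\delta$, for any given $\delta>0$. Both $(S_k(U))_U$ and $(R(U))_U$ are probability vectors, so they have the same limit.
\end{proof}

We now fix a branch of $\log w$. Let
$$\hat\Omega_m=\{(x,\zeta)\in\Omega_m\times\C:e^\zeta=w(x)\},\qquad \hat\BB=\{(\zeta,u):(e^\zeta,u)\in\BB\},$$
and let $\hat\pi=(\zeta,u)$. A \emph{tube of depth $m$} is a connected component $V$ of $\hat\Omega_m$. As before there are finitely many, and $S(V)$ is defined by lifting $S$ and pushing it forward to $\hat\BB$. The tubes over a given $U$ are permuted transitively by $\zeta\mapsto\zeta+2\pi i$, so they share the mass $S(U)$ equally. Hence Proposition~\ref{masses} holds for tubes too. We often omit $\zeta$ from the notation.

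\section{Dynamics along the tubes}
\label{dynamics}

\subsection{Conjugacies}
By Lemma~\ref{omega}(2) there are holomorphic functions
$$\xi_j=\log\Phi_x(a_{j,N})=e_j\zeta+o(1)\qquad(j\in J)$$
on $\hat\Omega_{m_0}$. The \emph{nodes} of $\xi=(\xi_j)$ are the numbers $\kappa\operatorname{Re}\xi_{j(l)}$, where $c_l$ is free and $\kappa\in\lambda_ld^{\ZZ}$. They are the values of $g_x$ on the grand orbits of the free critical points. By \eqref{heights}, their order is the same for all $\xi$ within distance $2$ of a point $(e_j\zeta)_j$ with $\operatorname{Re}\zeta>\log\rho_0$.

Given two such points $\xi,\xi'$, let $\beta:(0,\infty)\to\C$ be affine between consecutive nodes of $\xi$, with
$$\beta(\kappa\operatorname{Re}\xi_j)=\kappa(\xi_j'-i\operatorname{Im}\xi_j)$$
at the nodes. Put $\Lambda_{\xi,\xi'}(e^{s+i\vartheta})=e^{\beta(s)+i\vartheta}$. This is a quasiconformal homeomorphism of $\{|z|>1\}$ which commutes with $z^d$ and depends holomorphically on $\xi'$. For $\kappa$ and $j=j(l)$ as above and $|\omega|=1$, it sends $\omega e^{\kappa\xi_j}$ to $\omega e^{\kappa\xi'_j}$. When $q=1$ it is the wringing map of \cite{BH1}.

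Write $\cA_x^r=\{g_x>d^{-r}G(x)\}$. This set is connected.

\begin{lemma}
\label{conjugacy}
Let $(x_s)_{0\le s\le1}$ be a path in a tube of depth $m$, and let $0\le r\le m-N-1$. The maps
$$h_s=\Phi_{x_s}^{-1}\circ\Lambda_{\xi(x_0),\xi(x_s)}\circ\Phi_{x_0}$$
extend to a continuous family of homeomorphisms $\cA^r_{x_0}\to\cA^r_{x_s}$ conjugating $f_{x_0}$ to $f_{x_s}$. They respect the marking of the free critical orbits. The extension is determined by $x_0$ and $x_s$, and $h_s(z)$ depends locally holomorphically on $x_s$.
\end{lemma}

\begin{proof}
Let $c_l$ be free and let $k$ be large. By \eqref{star}, the holomorphic function $\Phi_x(a_{l,k})\exp(-\lambda_ld^{k-N}\xi_{j(l)})$ has modulus one, so it is constant on the tube. Hence $h_s(a_{l,k}(x_0))=a_{l,k}(x_s)$.

Suppose that the family has been constructed on $\cA^r$. If $a_{l,k'}$ lies in $\cA^r$ for some $k'<k$, then $h_s^{-1}(a_{l,k'}(x_s))$ moves continuously in the finite set $f_{x_0}^{-(k-k')}(a_{l,k}(x_0))$. So it is constant, and the marking is respected.

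If $r+1\le m-N-1$, all critical points in $\cA^{r+1}_{x_s}$ are free, by Lemma~\ref{omega}(2). Thus the maps $h_s^{-1}\circ f_{x_s}:\cA^{r+1}_{x_s}\to\cA^r_{x_0}$ form a continuous family of branched covers with fixed critical values. Such a family is trivial over $[0,1]$, and its trivialization extends $h_s$ to $\cA^{r+1}$. The last two assertions follow from the equation $f_{x_s}^r\circ h_s=h_s\circ f_{x_0}^r$ and uniqueness of lifts.
\end{proof}

\subsection{Recurrence of the bound critical points}
Choose $1/d<\alpha'<\alpha<1$ such that $[\alpha'G,\alpha G]$ contains no node at any point of $\Omega_{m_0}$. A \emph{piece of depth $r$} is a component of $\{g_x<d^{1-r}\alpha G(x)\}$, and $P_r(z)$ is the piece containing $z$.

There is one piece of depth $0$. On $\Omega_{m_0}$ the level $\alpha G$ is regular for $g_x$, so the pieces of depth $1$ are Jordan domains which move continuously with $x$. There are at least two of them, since some critical point has height $G$. Each has $\mu_x$-measure $\delta/d$, where $\delta\le d-1$ is the degree of $f_x$ on it. For $x\in Z_0\cap\Omega_{m_0}$, the pieces of all depths are Jordan domains, and $f_x$ maps $P_{r+1}(z)$ properly onto $P_r(f_x(z))$.

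Call $x\in Z_0\cap\Omega_{m_0}$ \emph{typical} if no bound critical point is preperiodic at $x$, and there is a $D$ such that, for infinitely many $r$,
\begin{equation}
\label{typ}
\deg\bigl(f_x^r|_{P_r(c)}\bigr)\le D\quad\text{for every bound critical point }c.
\end{equation}

\begin{prop}
\label{typical}
Let $\sigma$ be a smooth nonnegative form of top degree with compact support in $\hat\BB$, and let $\nu=R\wedge\hat\pi^*\sigma$. Then $\nu$-almost every point is typical.
\end{prop}

\begin{proof}
Preperiodicity of a bound critical point occurs on a countable union of proper subvarieties, which is negligible.

Let $c_i$ be bound, and let $c_l$ be bound or passive. For $k,s\ge0$, let $E_{k,s}$ be the set where $a_{i,k+s}\in P_1(a_{l,s})$. On a tube of depth at least $s+m_0$ we have $g_x(a_{l,s})<G/d$, so $P(x)=P_1(a_{l,s}(x))$ is defined and moves continuously. For the same reason, membership in $E_{k,s}$ is constant on each tube of depth $k+s+m_0$. We claim that for any tube $V$ of depth $m\ge s+m_0$,
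\begin{equation}
\label{mixing}
\nu(V\cap E_{k,s})\le\bigl(1-1/d+Cd^{m-k-s}\bigr)\nu(V),
\end{equation}
with $C$ independent of $V,m,k,s$.

The number $p=\mu_x(P(x))\le1-1/d$ is constant on $V$. Put
$$v(x,z)=\int_{P(x)}\log|z-y|\,d\mu_x(y).$$
Approximate $\mu_x$ by the iterated preimages of $a_{l,s}(x)$. Those lying in $P(x)$ are the roots of a polynomial with coefficients holomorphic on $V$, and so are the others. It follows that $v$ is pluriharmonic outside $\{z\in P(x),\ g_x(z)\le G/d\}$, and that $g-v$ is pluriharmonic on $\{z\in P(x)\}$. Hence $v$ is continuous and $dd^cv=\mathbf 1_{z\in P(x)}\,dd^cg$.

Over $\supp\sigma$, all the $K_x$ lie in a fixed disc. So $v\le p\log^+|z|+O(1)$, $g-v\le(1-p)\log^+|z|+O(1)$ and $g=\log^+|z|+O(1)$. Therefore
$$\phi(x)=v(x,a_{i,k+s})-p\,g_x(a_{i,k+s})$$
is bounded over $\supp\sigma$ independently of $V,m,k,s$. With $i'=j(i)$, it satisfies
$$dd^c\phi=(\mathbf 1_{E_{k,s}}-p)\,\lambda_id^{k+s}\,T_{i'}.$$

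Write $\nu=T_{i'}\wedge\Gamma$, where $\Gamma$ is the product of the remaining factors, and let
$$\psi=\max\{0,1-d^mG_{i'}\}=d^m\bigl(\max\{G_{i'},d^{-m}\}-G_{i'}\bigr).$$
By Lemma~\ref{omega}(3), $\psi$ has compact support in $V\cap\supp\Gamma$. So $dd^c\psi\wedge\Gamma$ has integral zero on $V$, and its total variation there is at most $2d^m\nu(V)$. Since $\psi=1$ on $\supp\nu$, integration by parts gives
$$\lambda_id^{k+s}\bigl(\nu(V\cap E_{k,s})-p\,\nu(V)\bigr)=\int_V\phi\,dd^c\psi\wedge\Gamma\le Cd^m\nu(V).$$
This proves \eqref{mixing}.

Choose $k_1$ with $Cd^{-k_1}\le1/(2d)$, and set $k_0=k_1+m_0$ and $\theta=1-1/(2d)$. For $k\ge k_0$, apply \eqref{mixing} with $m=k+s-k_1$. Membership in $E_{k,s'}$ for $s'\le s-k_0$ is constant on tubes of that depth. By induction,
$$\nu\Bigl(\bigcap_{s<t}E_{k,s}\Bigr)\le\theta^{\lfloor t/k_0\rfloor}\|\nu\|.$$
The set on the left contains every $x\in\supp\nu$ for which $c_l\in P_t(a_{i,k})$.

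Now $\deg(f_x^r|_{P_r(c_i)})$ is the product over $0\le k<r$ of the degrees of $f_x$ on $P_{r-k}(a_{i,k})$. Take $t_0$ so large that pieces of depth $t_0$ contain no free critical point. Outside a set of measure $O(\theta^{t_0/k_0})$, uniformly in $r$, all factors with $k_0\le k\le r-t_0$ equal $1$ for every bound $c_i$. There \eqref{typ} holds with $D=d^{k_0+t_0}$. By Fatou's lemma it holds for infinitely many $r$ outside a set of measure $O(\theta^{t_0/k_0})$. Let $t_0\to\infty$.
\end{proof}

\section{Shrinking of the tubes}
\label{shrinking}

\begin{prop}
\label{shrink}
Let $x$ be typical. Suppose that $(x,\zeta)$ and $(x',\zeta)$ lie in the same tube at every depth, and that $u(x)=u(x')$. Then $x=x'$.
\end{prop}

Fix such points, and write $f=f_x$ and $f'=f_{x'}$. Lemma~\ref{conjugacy}, applied at all depths, gives a conjugacy $h:\C\setminus K_x\to\C\setminus K_{x'}$. We will show that it extends across $K_x$. A component $C$ of $K_x$ is the intersection of its pieces $P_r(C)$. We call $C$ \emph{thin} if $\deg(f^r|_{P_r(C)})$ is bounded along a subsequence.

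For a piece $P$ of depth $r$, let $A(P)=P\cap\{g_x>d^{1-r}\alpha'G\}$. These sets are disjoint annuli, and $A(P)$ surrounds $P\cap K_x$. The modulus of $A(P)$ is a constant divided by $\deg(f^r|_P)$. So the moduli of the annuli around a thin component have infinite sum, and a thin component is a point.

\begin{lemma}
\label{thin}
If $C$ is not thin, then it is preperiodic, the cycle on which it lands contains a critical point, and all critical points in its forward orbit are passive.
\end{lemma}

\begin{proof}
By \eqref{typ}, the component of a bound critical point is a point, and this point is not preperiodic. So the orbit of a preperiodic component contains only passive critical points. If its cycle contains none, it is clearly thin. It remains to show that a wandering component $C$ is thin. Let $\cO$ be the finite union of the forward orbits of the passive critical points. We only consider depths $r$ so large that the pieces contain no free critical point.

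Suppose first that, for every $r$, the orbit of $C$ enters $P_r(c)$ for some bound $c$. Take $r$ satisfying \eqref{typ} and so large that these pieces avoid $\cO$. Let $k$ be the first time of entry. For $s<k$, the piece $P_{r+k-s}(f^sC)$ contains no bound critical point, by minimality of $k$. It contains no passive one either, since its image under $f^{k-s}$ avoids $\cO$. Hence $f^{r+k}$ has degree at most $D$ on $P_{r+k}(C)$.

Otherwise, fix $r$ such that the orbit of $C$ avoids $P_r(c)$ for all bound $c$. Increase $r$ so that the components of $K_x$ meeting $\cO$ lie in distinct pieces of depth $r-1$, and so that these pieces contain no critical points outside those components. If $P_r(f^kC)$ avoids $\cO$, then as above $f^{r+k}$ has degree at most $d^r$ on $P_{r+k}(C)$. It suffices to see that this happens for infinitely many $k$.

If not, then $P_r(f^kC)=P_r(o_k)$ with $o_k\in\cO$ for all large $k$. The points $f(o_k)$ and $o_{k+1}$ lie in the same component of $K_x$, and $f|_{P_r(o_k)}$ is branched only over that component. So each $P_t(o_{k+1})$ with $t\ge r$ has connected preimage in $P_r(o_k)$. Induction on $t$ gives $P_t(f^kC)=P_t(o_k)$ for all $t$. Thus $o_k\in f^kC$, which is impossible for a wandering $C$.
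\end{proof}

\begin{lemma}
\label{hybrid}
If $C$ is not thin, there is a quasiconformal homeomorphism $\chi$ of $\C$ which agrees with $h$ on $\partial P_r(C)$ for all large $r$, satisfies $\bar\partial\chi=0$ almost everywhere on $C$, and sends each $c_l(x)\in C$ to $c_l(x')$.
\end{lemma}

\begin{proof}
Let $\cC$ be the finite union of the components in the forward orbit of $C$, and let $W_r$ be the union of their pieces of depth $r$. Fix $r$ so large that these pieces are distinct and contain no critical points outside $\cC$. Then $(f|_{W_{r+1}})^{-t}(W_r)=W_{r+t}$. Put
$$E_t=\overline{W}_{r+t}\cap\{g_x\ge d^{-r-t}\alpha G\}.$$
This is the $t$-th preimage of $E_0$ under the same restriction. It contains $\partial W_{r+t}$ and $\partial W_{r+t+1}$, and it meets each component of $\overline W_{r+t}$ in a connected set.

Join $x$ to $x'$ by a chain of holomorphic discs in their common tube of depth $r+m_0$. Lemma~\ref{conjugacy} gives a holomorphic motion of $E_0$ over each disc. No critical point, and no point of a passive critical orbit, can cross the moving boundary curves. So the moving $W_{r+1}$ always contains the same passive critical points, and their orbits stay in it. The motion therefore lifts to $\bigcup_tE_t$.

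Extend the motions to $\C$ by \cite{Slo} and compose them. We get a quasiconformal map $\chi_0$ conjugating $f$ to $f'$ on $\bigcup_{t\ge1}E_t$, and by continuity on $\partial\cC$. It equals $h$ on $E_0$, and hence on every $E_t$ by uniqueness of lifts.

On the periodic components of $\cC$ and of $\chi_0(\cC)$, the return maps are polynomial-like with connected Julia sets and finite critical orbits. By straightening \cite{DH}, they are hybrid equivalent to PCF polynomials. We use the standard properties of the latter. The set $\partial\cC$ has area zero. The interior components of $\cC$ are Jordan domains whose diameters tend to zero. They can be uniformized by the unit disc so that $f$ maps each to the next by a power map (see also \cite{Mil}). The same holds for $f'$ on $\chi_0(\cC)$.

An orientation preserving circle homeomorphism commuting with $z^\delta$, $\delta\ge2$, is a rotation, and its lifts under power maps are rotations. So on the boundary of each interior component, $\chi_0$ agrees with a conformal isomorphism which preserves centers. Replace $\chi_0$ inside each component by that isomorphism. The resulting homeomorphism $\chi$ is quasiconformal by Rickman's lemma (see \cite[Chapter I]{DH}).

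It remains to check the marking. The conjugacy on $\partial\cC$ preserves local degrees throughout the motion, so the marked critical points on $\partial\cC$ follow the motion. Any other critical point in $\cC$ stays in its moving interior component, and is its center.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{shrink}]
Let $\xi=\xi(x)$, and let $\xi'$ range over the unit ball centered at $\xi$. Spread the Beltrami coefficient of $\Lambda_{\xi,\xi'}\circ\Phi_x$ to the basin of infinity by pulling back under $f$, and extend it by zero on $K_x$. The measurable Riemann mapping theorem gives a quasiconformal conjugacy $\varphi$ from $f$ to a polynomial $f_{x(\xi')}$. We mark its critical points by $\varphi(c_l)$ and normalize it by
$$\Phi_{x(\xi')}\circ\varphi=\Lambda_{\xi,\xi'}\circ\Phi_x.$$
As in \cite{BH1}, $x(\xi')\in\cP$ depends holomorphically on $\xi'$, and $x(\xi)=x$.

Now take $\xi'=\xi(x')=\xi+o(1)$. We claim that $x'=x(\xi')$. The map $H=h\circ\varphi^{-1}$ is conformal outside $\varphi(K_x)$, and $H(z)=z+O(1/z)$. We show that $\oint H(z)z^k\,dz=0$ over a large circle for each $k\ge0$, by a length--area argument in the manner of \cite{AB}.

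Foliate each annulus $\varphi(A(P))$ by the circles of its conformal model. To such a curve $\gamma$ attach a number $s(\gamma)$: the sum of the moduli of the annuli $\varphi(A(P'))$ with $P'\supsetneq P$, plus the modulus of the part of $\varphi(A(P))$ outside $\gamma$. Let $|\gamma|$ be its length in the metric $(1+|H'|)|dz|$. The annuli are disjoint and have finite total area in this metric. By the Cauchy--Schwarz inequality,
$$\int_0^\infty\sum_{s(\gamma)=s}|\gamma|^2\,ds<\infty.$$

Given $\delta>0$, choose $s$ for which the sum is less than $\delta$, avoiding the countably many values which correspond to boundaries of annuli. The image of every thin component is surrounded by a curve with $s(\gamma)=s$. Subtracting from $H$ one of its values on $\gamma$, we see that $|\oint_\gamma Hz^k\,dz|\le C_k|\gamma|^2$.

The other components form a countable set $C_1,C_2,\dots$, by Lemma~\ref{thin}. With $\chi$ given by Lemma~\ref{hybrid} for $C_t$,
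$$\oint_{\varphi(\partial P_r(C_t))}Hz^k\,dz=\int_{\varphi(P_r(C_t))}z^k\,\bar\partial(\chi\circ\varphi^{-1})\wedge dz\longrightarrow0\qquad(r\to\infty).$$
Choose $r=r(t)$ so that this integral is less than $2^{-t}\delta$ in modulus.

The Jordan domains chosen in the last two paragraphs cover the compact set $\varphi(K_x)$, and any two are nested or disjoint. Extract a finite disjoint subcover. Cauchy's theorem gives $|\oint Hz^k\,dz|\le(C_k+1)\delta$. As $\delta$ is arbitrary, $H$ is the identity and $f'=f_{x(\xi')}$.

The markings agree as well. For free critical points this is part of Lemma~\ref{conjugacy}. If $c_l(x)$ lies in a component $C$ of $K_x$, then by continuity along paths in deep tubes, $c_l(x')$ lies inside $h(\partial P_r(C))$ for every $r$. Thus $c_l(x')\in\varphi(C)$, which suffices if $C$ is thin. Otherwise $\chi\circ\varphi^{-1}$ is the identity on $\partial\varphi(C)$ and holomorphic in the interior. So it is the identity on $\varphi(C)$, and $c_l(x')=\chi(c_l(x))=\varphi(c_l(x))$. The claim follows.

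Finally, on the unit ball about $\xi$ we have $G(x(\xi'))=G(x)+O(1)$ and $\Phi_{x(\xi')}(a_{j,N})=e^{\xi'_j}$. By \eqref{est1} and \eqref{est2}, $\log w_j(x(\xi'))=\xi'_j+o(1)$ uniformly there. By Cauchy's estimates, $\xi'\mapsto(w_j(x(\xi')))_j$ is injective on the ball of radius $1/2$. Since $w_j(x')=w_j(x)$ for all $j$, we conclude that $\xi(x')=\xi$ and $x'=x$.
\end{proof}

\begin{cor}
\label{far}
Let $S$ be a limit of a subsequence of $(S_k)$. Then $S\wedge\pi^*\sigma=R\wedge\pi^*\sigma$ for every smooth form $\sigma$ of top degree with compact support in $\BB$.
\end{cor}

\begin{proof}
The current $S$ is supported in $Z_0$. Since $\pi$ is proper on a closed set containing $\supp S_k$ for all large $k$, the masses pass to the limit. So $\deg S=1$, and $S(V)=R(V)$ for every tube $V$ by Proposition~\ref{masses}.

We may assume that $\sigma\ge0$ and work on $\hat\BB$. Let $\Pi$ send a point $(x,\zeta)$ over $Z_0$ to $\hat\pi(x,\zeta)$ together with the sequence of tubes containing it. This map is continuous, and the measures $S\wedge\hat\pi^*\sigma$ and $R\wedge\hat\pi^*\sigma$ have the same image under it. If $F$ is a compact set of typical points, then $\Pi^{-1}(\Pi(F))=F$ by Proposition~\ref{shrink}, so the two measures agree on $F$. They have the same total mass, and the second is carried by the typical points by Proposition~\ref{typical}. Hence they are equal.
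\end{proof}

\section{From infinity to all slices}
\label{propagation}

\begin{prop}
\label{spread}
Let $S$ be as in Corollary~\ref{far}, and let $\mathrm{vol}$ be the Euclidean volume form of $\C^q$. Then $S\wedge\pi^*\mathrm{vol}=R\wedge\pi^*\mathrm{vol}$.
\end{prop}

\begin{proof}
Fix radii $\rho_1,\dots,\rho_{q-1}>0$, and let $S'$ and $R'$ be the products of $S$ and $R$ with $\bigwedge_jdd^c\log^+|u_j/\rho_j|$. Choose $w_*$ with $|w_*|>2+\max\{\rho_0,\dots,\rho_{q-1}\}$, and put
$$W=w-w_*,\qquad \gamma_\rho=\log\max\{|W|,\rho\},\qquad \sigma_\rho=dd^c\gamma_\rho.$$
By Corollary~\ref{far} and uniform approximation of potentials, the identity
\begin{equation}
\label{circle}
S'\wedge\sigma_\rho=R'\wedge\sigma_\rho
\end{equation}
holds for $\rho\le1$. We will prove it for all $\rho>1$. Integrating first in $\rho$ and then in the $\rho_j$ gives the proposition.

Fix $\rho>1$ and let
$$H=\max\Bigl\{\max_{i\in I}dG_i,\ \max_j\log^+|u_j/\rho_j|,\ \log|W/2\rho|\Bigr\},$$
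where $dG_i$ means $d$ times $G_i$. By \eqref{est1} and Lemma~\ref{omega}(1), $H$ differs from $\log\max\{1,|w|,|u_j|,|a_{i,1}|\}$ by a bounded function. So on a suitable $X$ the current $\Theta=dd^cH+\sigma_\rho$ extends as a closed positive current with bounded local potentials.

By \eqref{max}, on $\{|W|<2\rho\}$ we have $(dd^cH)^n=0$ and $(dd^cH)^{n-1}=cR'$ for some $c>0$. Also $\sigma_\rho^2=0$. Hence $\Theta^n$ is a nonzero measure carried by $\{|W|\ge\rho\}$, and
\begin{equation}
\label{slices}
\sigma\wedge\Theta^{n-1}=c\,R'\wedge\sigma\qquad\text{for }\sigma\in\{\sigma_1,\sigma_\rho\}.
\end{equation}

\emph{Step 1: an envelope.} Let $\phi$ be a real test function on $\cP$, and let $\eta>0$ be small. Let $v$ be the upper semicontinuous regularization of the supremum of all $\Theta$-psh functions on $X$ which are at most $\eta\phi$ on $\{|W|\ge\rho\}$. Constants are $\Theta$-psh, so the domination principle \cite[Corollary 2.5]{BEGZ} gives $|v|\le\eta\sup|\phi|$. We have $v\le\eta\phi$ everywhere on $\{|W|>\rho\}$, and outside a pluripolar set on $\{|W|=\rho\}$.

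Put $\Theta_v=\Theta+dd^cv$. By balayage \cite{BT}, $\Theta_v^n$ vanishes on $\{|W|<\rho\}$ and on $\{v<\eta\phi\}$. So $v=\eta\phi$ almost everywhere for $\Theta_v^n$. Set
$$\Xi=\sum_{s=0}^{n-1}\Theta_v^s\wedge\Theta^{n-1-s},\qquad \mathcal E=\int dv\wedge d^cv\wedge\Xi=\int v\,(\Theta^n-\Theta_v^n).$$
Then
$$\mathcal E+\int(\eta\phi-v)\,\Theta^n=\eta\int\phi\,(\Theta^n-\Theta_v^n)=-\eta\int v\,dd^c\phi\wedge\Xi=O(\eta^2),$$
because the mass of $\Xi$ is cohomological. Both terms on the left are nonnegative. Since $\sigma_\rho\le\Theta$, we obtain
\begin{equation}
\label{energy}
\mathcal E=O(\eta^2),\qquad \int v\,R'\wedge\sigma_\rho=\eta\int\phi\,R'\wedge\sigma_\rho+O(\eta^2).
\end{equation}

\emph{Step 2: an inequality for $R'$.} The function $\gamma_\rho-\gamma_1$ vanishes on $\{|W|\ge\rho\}$, which carries both $\Theta^n$ and $\Theta_v^n$. Therefore
$$\int v\,(\sigma_\rho-\sigma_1)\wedge\Xi=\int(\gamma_\rho-\gamma_1)(\Theta_v^n-\Theta^n)=0.$$
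For $\sigma\in\{\sigma_1,\sigma_\rho\}$, integration by parts gives
$$\int v\,\sigma\wedge\Xi=n\int v\,\sigma\wedge\Theta^{n-1}-\sum_{s=0}^{n-2}(n-1-s)\int dv\wedge d^cv\wedge\sigma\wedge\Theta_v^s\wedge\Theta^{n-2-s}.$$
The last sum is nonnegative. For $\sigma=\sigma_\rho\le\Theta$ it is at most $n\mathcal E$. Combining this with \eqref{slices} and \eqref{energy}, we get
\begin{equation}
\label{Rside}
\int v\,R'\wedge\sigma_1\ge\eta\int\phi\,R'\wedge\sigma_\rho-O(\eta^2).
\end{equation}

\emph{Step 3: an inequality for $S'$.} The function $\psi=v+H+\gamma_\rho$ is psh and locally bounded on $\tilde Z$. The set $\supp S'\cap\{|W|\le2\rho\}$ is compact, and $H$ vanishes on it. Choose a polynomial $Q$ with $|Q|\le1$ on this set, not identically zero on $Z$, and vanishing wherever $\tilde Z\to Z$ is not an isomorphism.

For $\delta>0$ and large $C$, the function $\psi_\delta=\max\{\psi+\delta\log|Q|,-C\}$ is psh on $Z$ and constant near the singular locus. For $\rho<\rho'<2\rho$,
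$$\int\psi_\delta\,S'\wedge(\sigma_{\rho'}-\sigma_1)=\int(\gamma_{\rho'}-\gamma_1)\,dd^c\psi_\delta\wedge S'\ge0.$$
On the support of $S'\wedge\sigma_{\rho'}$ we have $\psi_\delta\le\eta\phi+\log\rho'$. The measure $S'\wedge\sigma_1=R'\wedge\sigma_1$ has the same total mass and does not charge $\{Q=0\}$. Almost everywhere for it, $\psi_\delta\to v+\log\rho$ as $\delta\to0$. Letting $\delta\to0$ and then $\rho'\to\rho$, we find
$$\int v\,R'\wedge\sigma_1\le\eta\int\phi\,S'\wedge\sigma_\rho.$$

Compare this with \eqref{Rside}, divide by $\eta$, and let $\eta\to0$. We obtain $\int\phi\,R'\wedge\sigma_\rho\le\int\phi\,S'\wedge\sigma_\rho$. The same inequality for $-\phi$ proves \eqref{circle}.
\end{proof}

\section{Rigidity of currents and limits of special subvarieties}
\label{conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
The $S_k$ have locally bounded mass, so it suffices to identify a subsequential limit $S$. We have $dw\wedge du_1\wedge\dots\wedge du_{q-1}=dw_0\wedge\dots\wedge dw_{q-1}$. Thus Proposition~\ref{spread} says that
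$$(S-R)\wedge\bigwedge_{j\in J}dd^c|a_{j,N}+\ell_j|^2=0$$
for all linear forms $\ell_j$. Replace $\ell_j$ by $t\ell_j$ and take the leading coefficient in $t$. This gives $(S-R)\wedge\bigwedge_jdd^c|\ell_j|^2=0$. Such products span the constant $(q,q)$-forms, so $S=R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{extremal}]
The map $(a_{j,1})_{j<q}$ is proper on $K_q$, and $\log^+\max_j|a_{j,1}|=d\cdot G+O(1)$ there. So every closed positive current of bidimension $(q,q)$ supported in $K_q$ has finite degree, and this degree is positive if the current is nonzero. Apply Theorem~\ref{main} to a constant sequence, with $Z=\cP$. For extremality, note that a positive current dominated by $T_q\wedge\dots\wedge T_{d-2}$ is supported in $K_q$ and charges no hypersurface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classification}]
Suppose that a closed positive current charges no subvariety of dimension less than $n$. Its restrictions to the irreducible subvarieties of dimension $n$ are closed, by the Skoda--El Mir theorem. They are mutually singular, so only countably many are nonzero. Subtract them and continue with $n+1$. In this way we reduce to a nonzero current $S$ supported on an irreducible $Z$ of dimension $n\ge q$ and charging no proper subvariety of $Z$.

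We claim that $Z$ is special and adapted. Since there are at least $n$ classes, it suffices to show that at most $n-q$ of them meet $\{c_q,\dots,c_{d-2}\}$. If not, Theorem~\ref{JX} gives $I'\subset\{q,\dots,d-2\}$ with $|I'|=n-q+1$ and $T_{I'}\wedge[Z]\ne0$.

Choose a linear map $u:\cP\to\C^{q-1}$ and a smooth probability form $\sigma_0$ with compact support such that $S\wedge u^*\sigma_0$ and $T_{I'}\wedge[Z]\wedge u^*\sigma_0$ are both nonzero. After rescaling $u$, the form $\sigma_0$ is supported in the unit polydisc. Let $F$ be the divisor $D(\cdot)$ of the coordinate functions of $\cP$, and let
$$A_M=d^{-M}D\bigl((u_j^{d^M})_j,(a_{i,M})_{i\in I'}\bigr).$$
Then $A_M\le F$, so $A_M^{n-1}\cdot F\le F^n$, which does not depend on $M$. On the other hand,
$$A_M^n=\int_Zu^*\sigma_0\wedge\bigwedge_{i\in I'}d^{-M}dd^c\log^+|a_{i,M}|$$
has positive lower limit as $M\to\infty$. So Lemma~\ref{Siu} applies for all large $M$ with a fixed $t>0$.

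On the support of $S^\flat=S\wedge u^*\sigma_0$ we have $\gamma_{A_M}\le d^{-M}\log\|x\|+O(1)$ and $\gamma_F\ge\log\|x\|$. Taking $d^{-M}<t$, we obtain a polynomial $Q$, nonzero on $Z$, which tends to $0$ at infinity on $\supp S^\flat$.

Let $\chi$ be a smooth convex function which vanishes on $(-\infty,\delta]$ and is strictly increasing afterwards, where $\delta>0$. Then $\chi(|Q|^2)$ has compact support on $\supp S^\flat$. So the positive measure $dd^c\chi(|Q|^2)\wedge S^\flat$ is zero, and $dQ\wedge S^\flat=0$ on $\{|Q|^2>\delta\}$. Hence $\chi(|Q|^2)S^\flat$ is a closed positive current of bidimension $(1,1)$ with compact support in $\cP$, and it must vanish. Thus $S^\flat$ is carried by $\{Q=0\}$, contrary to our assumption on $S$. This proves the claim.

If $n=q$, then $S$ is a multiple of $[Z]$. If $n>q$, then $c_0,\dots,c_{q-1}$ are the representatives of $q$ classes, and the Green functions of the other $n-q$ classes vanish on $\supp S$. Theorem~\ref{main}, applied to a constant sequence, shows that $S$ is a multiple of $R_Z$. The sum of the coefficients $t_Z$ is the degree of the original current, which is finite.
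\end{proof}

\begin{proof}[Proof of Theorem~\ref{CU}]
Each $Y_k$ is a component of a locus defined by $d-1-q$ equations, and at most $q$ critical points are active on it. So it is special of dimension $q$, and $c_0,\dots,c_{q-1}$ are active and pairwise unrelated on it. By \eqref{max}, their Green functions are nonzero and pairwise nonproportional on $Y_k$.

Pass to a subsequence which is generic in some $Z$. By Theorem~\ref{JX}, PCF parameters are Zariski dense in each $Y_k$, hence in $Z$, and $Z$ is special. Comparing Green functions on $Y_k$ shows that each of $c_0,\dots,c_{q-1}$ is alone in its class on $Z$. So $Z$ is adapted.

If $\dim Z=q$, the subsequence is constant. Otherwise Theorem~\ref{main}, with $\e_k=0$, gives $[Y_k]/\deg Y_k\to R_Z$. As $G$ is continuous, we may multiply by $(dd^cG)^q$, and \eqref{top} yields $\mu_{Y_k}\to\mu_Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{curves}]
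The variety $Z$ is special by Theorem~\ref{JX}, and (1) is the case $q=1$ of Theorem~\ref{main}.

The largest ratio among the representatives is $1$. So in case (2), two representatives $c_i,c_j$ have positive limiting ratios $t_i,t_j$. Let $S$ be a limit current. It has degree one, because the measures $\mu_{C_k}$ are supported in the compact set $\{G=0\}$. On $\supp S$ we have $G_i=t_iG$ and $G_j=t_jG$.

A nonzero current $T_{I'}\wedge[Z]$ of bidimension $(1,1)$ involves $n-1$ distinct classes, so $G_i$ or $G_j$ vanishes on its support. If $S$ were a multiple of it, then $G$ would vanish on $\supp S$. This is impossible, since a nonzero closed positive current of bidimension $(1,1)$ on $\cP$ has unbounded support.
\end{proof}

\begin{remark}
\label{example}
Let $d=3$, and for $k\ge2$ let $C_k$ be the curve defined by the polynomial
$$p_k=\frac{a_{0,k}-a_{1,k}}{a_{0,k-1}-a_{1,k-1}}.$$
On it the two critical orbits collide at time $k$, so its components are special. The leading weighted homogeneous part of $p_k$ is a product of distinct irreducible factors $a_{0,1}-\omega a_{1,1}$, with $\omega$ a primitive root of unity of order $3^{k-1}$. Hence $C_k$ is reduced.

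The functions $(2\cdot3^{k-1})^{-1}\log|p_k|$ are locally bounded above and converge to $G$ on $\{G_0\ne G_1\}$. So on $\{G>0\}$, every limit of $[C_k]/\deg C_k$ is a positive multiple of $dd^cG$. There this current is nonzero, is carried by $\{G_0=G_1\}$, and charges no curve. The limit is therefore not a multiple of $T_0$, of $T_1$, or of a special curve.
\end{remark}

\begin{remark}
In case (2) of Theorem~\ref{curves} we do not identify the limits in general. The proof of Proposition~\ref{spread} uses the vanishing of $(dd^cH)^n$ on $\{|W|<2\rho\}$. This vanishing fails for the potential that would replace $H$ when two unrelated critical points escape at comparable rates.
\end{remark}

\end{document}
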